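\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\tf}{\mathfrak t}
\newcommand{\lm}{\lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\perfd}{\mathrm{perfd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
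\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Hilbert functions of flat extensions]
{On the Conjecture of Lech and Hironaka about the Hilbert Functions of Flat Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(R,\m)\to(S,\n)$ be a flat local homomorphism of Noetherian local rings of the same dimension. The Conjecture of Lech and Hironaka predicts that $\lm(S/\n^n)\geq\lm(R/\m^n)$ for every $n.$ This inequality is proved for all $n$ beyond a bound which depends on $R$ alone, and for every $n$ if $e_0(S)<3e_0(R).$ In particular, if the two multiplicities agree then the Chern number of $S$ is at most that of $R.$ The main step is the sharp estimate $e_0(S)\geq(\edim S-\edim R+1)\,e_0(R),$ which contains the multiplicity inequalities of both Lech and Abhyankar. The results hold in every characteristic, and closed fibres of positive dimension are also treated.
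\end{abstract}

\maketitle

\section*{Introduction}

Let $(R,\m)$ be a Noetherian local ring of dimension $d,$ and let $\lm$ denote length. The Hilbert function of $R$ and its successive sum transforms are
$$
H^{(0)}_R(n)=\lm(\m^n/\m^{n+1}),\qquad H^{(i+1)}_R(n)=\sum_{j=0}^nH^{(i)}_R(j).
$$
For $n\gg0,$ the length $H^{(1)}_R(n)=\lm(R/\m^{n+1})$ is given by the Hilbert polynomial
$$
\sum_{i=0}^d(-1)^ie_i(R)\binom{n+d-i}{d-i}.
$$
Here $e_0(R)$ is the multiplicity and $e_1(R)$ is the {\bf Chern number} of $R.$ We write $\edim R$ for the embedding dimension, and we put $\codim R=\edim R-d.$

By a {\bf flat extension} $S/R$ we mean a flat local homomorphism $(R,\m)\to(S,\n)$ of Noetherian local rings. Its closed fibre $S/\m S$ has dimension $\delta=\dim S-\dim R.$

Mandal, Singh and Verma \cite{msv} compared Chern numbers across a finite cover which is birational or of finite length. Their aim was the Positivity Conjecture of Vasconcelos, afterwards proved for unmixed rings in \cite{ghm}. The present paper deals with the comparison across a flat extension, which is the subject of two older conjectures.

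{\bf The Multiplicity Conjecture of Lech} \cite{l1} says that $e_0(S)\geq e_0(R).$ Lech proved it for $d\leq2.$ Ma proved it for $d=3$ in equal characteristic \cite{ma1} and for a standard graded base over a perfect field \cite{ma2}. A proof in full generality appeared in a preprint of OpenAI \cite{oai} in September 2026.

{\bf The Conjecture of Lech and Hironaka} says that $H^{(1)}_S(n)\geq H^{(\delta+1)}_R(n)$ for every $n.$ Lech \cite{l2} asked in 1964 whether an inequality of this kind holds for some sum transform, and Hironaka \cite{hi} asked in 1970 whether the first one suffices. Lech settled the case $n=1$ and the case of a zero-dimensional complete intersection fibre. B.~Herzog \cite{he} proved it under conditions on the deformations of the fibre. Larfeldt and Lech \cite{ll} showed that the problem amounts to extending the localization inequality of Bennett and Singh \cite{be,si} from excellent rings to all local rings. For a general fibre, to our knowledge, the inequality was not known even for $n\gg0.$ The Multiplicity Conjecture gives no information when $e_0(S)=e_0(R),$ and there the comparison passes to the Chern numbers.

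We prove the Conjecture of Lech and Hironaka for every flat extension and all $n\geq n_0,$ where $n_0$ depends only on $R$ and $\delta,$ and not on $S.$ If $R$ is Cohen-Macaulay and $\dim S\geq1$ then one may take $n_0=2e_0(R)\dim S.$ If $e_0(S)<3e_0(R)$ then we prove it for every $n.$ The degrees $n<n_0$ remain open when $e_0(S)\geq3e_0(R).$

These results rest on a sharp form of the Multiplicity Conjecture: if the closed fibre is Cohen-Macaulay, in particular if $\delta=0,$ then
$$
e_0(S)\ \geq\ (\codim S-\codim R+1)\,e_0(R).
$$
When $R$ is a field this is Abhyankar's inequality \cite{ab}. It shows that a Cohen-Macaulay fibre is a complete intersection whenever equality holds in Lech's inequality. Our proof does not use \cite{oai}, and we claim no priority for anything that the two arguments may have in common.

In section 1, we collect what is needed about Cohen factorizations. Their use in this problem follows Ma \cite{ma1}.

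In section 2, we construct an Euler characteristic for perfect complexes over an absolute integral closure, which is nonnegative on modules. It plays the role of the Dutta multiplicity in the work of Roberts \cite{ro}. The idea of measuring a perfectoidization by the normalized length of Faltings is due to Cai, Lee, Ma, Schwede and Tucker \cite{clmst}.

In section 3, we bound the Euler characteristic of a complex from below in terms of the orders of its differentials. The bound is a local analogue of the lower multiplicity bound of Eisenbud and Schreyer \cite{es}. We use their supernatural bundles, placed on a blowup, and pair them with a complex as in \cite{ee}. The approach to Lech's inequality through lower bounds for such complexes comes from Iyengar, Ma and Walker \cite{imw}, who obtained bounds over standard graded rings.

In section 4, we prove the sharp multiplicity inequality. In the final section 5, we derive the results on Hilbert functions and Chern numbers, together with a localization inequality for arbitrary local rings.

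\section{The Conjecture of Lech and Hironaka}

\begin{conjecture}[{\bf The Conjecture of Lech and Hironaka}]\label{lh}
Let $S/R$ be a flat extension whose closed fibre has dimension $\delta.$ Then $H^{(1)}_S(n)\geq H^{(\delta+1)}_R(n)$ for every $n\geq0.$
\end{conjecture}

In this section, we relate the difference of the embedding dimensions to a projective dimension, and we recall why the conjecture holds when this difference is at most one. Throughout the section, $S/R$ is a flat extension of complete local rings with $\dim S=\dim R=d,$ and
$$
c=\edim S-\edim R.
$$

A {\bf Cohen factorization} of $S/R$ is a factorization $R\to T\to S$ through a complete local ring $(T,\tf)$ such that $T/R$ is a flat extension with regular closed fibre and $T\to S$ is surjective. It exists by \cite{afh}. Put $h=\dim T/\m T$ and $J=\ker(T\to S),$ and let $\xi_1,\ldots,\xi_h\in T$ lift a regular system of parameters of $T/\m T.$ The map $R[X_1,\ldots,X_h]_{(\m,X)}\to T$ given by $X_i\mapsto\xi_i$ is flat, and its closed fibre is a field. Hence
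$$
\dim T=d+h,\qquad \edim T=\edim R+h,\qquad e_0(T)=e_0(R).
$$

\begin{lemma}[{cf. \cite{ma1}}]\label{nagata}
We have $0\leq c\leq h,$ and $J$ contains a $T$-regular sequence $f=f_1,\ldots,f_{h-c}$ such that the ring $T'=T/(f)$ satisfies $\pd_{T'}S=c$ and $JT'\subseteq\tf^2T'.$
\end{lemma}

\begin{proof}
Since $T$ and $S$ are flat over $R,$ a minimal $T$-free resolution of $S$ reduces modulo $\m$ to a minimal resolution of the finite length module $S/\m S$ over the regular ring $T/\m T.$ So $\pd_TS=h.$

Suppose that $J\not\subseteq\tf^2.$ A nonzero ideal of finite projective dimension contains a nonzero divisor, so by prime avoidance there is a nonzero divisor $f_1\in J\setminus\tf^2.$ By a theorem of Nagata \cite[27.5]{nag}, we have $\pd_{T/(f_1)}S=\pd_TS-1.$ Repeat the argument with $T/(f_1).$ Each step lowers the embedding dimension by one, so the process stops after $\edim T-\edim S=h-c$ steps.
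\end{proof}

\begin{proposition}[{cf. \cite{l2,ma1}}]\label{ci}
If $c\leq1$ then $S/\m S$ is a complete intersection and $\lm(S/\n^n)\geq\lm(R/\m^n)$ for every $n.$
\end{proposition}

\begin{proof}
By the lemma, $JT'$ is zero if $c=0$ and principal if $c=1.$ So $J$ is generated by $h$ elements $g_1,\ldots,g_h,$ which gives the first assertion. Put
$$
E=T[X]/(\tf^n,\ g_1+X\xi_1,\ldots,g_h+X\xi_h).
$$
A prime filtration of $E$ shows that
$$
\lm(S/\n^n)=\lm(E/XE)\geq\lm(E/XE)-\lm(0:_EX)=\lm(E_{\tf[X]}).
$$
The elements $g_i+X\xi_i$ form a regular system of parameters of the closed fibre of $T[X]_{\tf[X]}$ over $R.$ So the quotient of $T[X]_{\tf[X]}$ by these elements is flat over $R,$ with maximal ideal generated by $\m.$ Therefore $\lm(E_{\tf[X]})=\lm(R/\m^n).$
\end{proof}

For larger $c$ we need a factorization of a special kind.

\begin{lemma}\label{etale}
Assume that $R$ is a domain and that $k=S/\n$ is algebraically closed of characteristic $p>0.$ Then $T$ can be chosen finite over a power series ring $A$ over $k$ or over the Witt ring $W(k),$ with $\dim A=\dim T,$ in such a way that $T[1/g]$ is \'etale over $A[1/g]$ for some $g\in A$ which is a nonzero divisor on $S.$
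\end{lemma}

\begin{proof}
There is a subring $A_0=V[[t_1,\ldots,t_m]]$ of $R,$ with the same residue field, over which $R$ is finite and generically \'etale. Here $V$ is a Cohen ring if $R$ has characteristic zero. If $R$ has characteristic $p$ then $V$ is a field, and the assertion is the theorem of Cohen and Gabber \cite{ks}. Choose $0\neq g\in A_0$ such that $R[1/g]$ is \'etale over $A_0[1/g].$ By flatness, $g$ is a nonzero divisor on $S.$

Write $S$ as a quotient of a power series ring $P$ over $W(k)$ or over $k,$ according as $R$ has characteristic zero or $p.$ By formal smoothness, $V\to S$ lifts to a local map $V\to P.$ Put $A=P[[t_1,\ldots,t_m]].$ A regular system of parameters of $A_0$ is part of one of $A,$ so $A/A_0$ is a flat extension with regular closed fibre. The maps $P\to S$ and $A_0\to S$ define a surjection $A\to S.$ The ring $T=R\otimes_{A_0}A$ has the required properties.
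\end{proof}

\section{An Euler Characteristic over the Absolute Integral Closure}

In this section, we construct a substitute for length over an absolute integral closure. Let $k$ be an algebraically closed field of characteristic $p>0.$ Let $A$ be either $k[[x_1,\ldots,x_r]]$ or $W(k)[[x_2,\ldots,x_r]],$ and put $x_1=p$ in the second case. We write $x^j$ for the sequence $x_1^j,\ldots,x_r^j$ and $K(x^j)$ for its Koszul complex, and similarly for other sequences.

Let $A^+$ be the integral closure of $A$ in an algebraic closure of its fraction field. It is the directed union of its finite $A$-subalgebras $D,$ each of which is a complete local domain. Let $B$ be the $p$-adic completion of $A^+,$ so that $B=A^+$ in characteristic $p.$ We use the following two theorems.

\medskip\noindent
{\bf Cohen-Macaulay Theorem} (\cite{hh1}, \cite[Corollary 5.17]{bhatt}){\bf :} Every system of parameters of $D$ is a regular sequence on $B.$

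\medskip\noindent
{\bf Brian\c con-Skoda Theorem} (\cite{hh2} in characteristic $p,$ \cite{rs} in mixed characteristic; see also \cite{mmrs}){\bf :} If an ideal $\q$ of $D$ is generated by $r$ elements then $\overline{\q^M}\subseteq\q^{M-r+1}B$ for every $M\geq r.$

\medskip
If $u$ is a system of parameters of $D$ then $K(u)\otimes A^+\to K(u)\otimes B$ is a quasi-isomorphism. Indeed, in mixed characteristic $p$ acts bijectively on $B/A^+,$ while $(u)$ contains a power of $p.$ Thus $K(u)\otimes A^+$ resolves $A^+/uA^+=B/uB.$

For powers $q$ of $p,$ put $A_q=A[x_1^{1/q},\ldots,x_r^{1/q}],$ with compatible roots in $A^+.$ The $p$-adic completion $A_\infty$ of $\bigcup A_q$ is a perfectoid ring. The {\bf normalized length} of Faltings (\cite{fa}; see also \cite{clmst}) assigns a value $\lm_\infty(N)\in[0,\infty]$ to each $A_\infty$-module $N$ killed by a power of $(x).$ It is additive on exact sequences, and it is the supremum of its values on finitely generated submodules. For an $A_q$-module $N$ of finite length we have $\lm_\infty(N\otimes_{A_q}A_\infty)=\lm(N)/q^r.$

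For $0\neq g\in A,$ let $I_g$ be the kernel of the map from $A_\infty$ to the perfectoidization $(A_\infty/gA_\infty)_{\perfd}.$ This map is surjective by \cite[Theorem 7.4]{bs}. In characteristic $p,$ perfectoidization is perfection and $I_g$ is the radical of $gA_\infty.$

\medskip\noindent
{\bf Almost Purity Theorem} (\cite[Theorem 10.9]{bs}){\bf :} Suppose that $D[1/g]$ is \'etale over $A[1/g].$ Then $C=(D\otimes_AA_\infty)_{\perfd}$ is a perfectoid ring, universal among perfectoid $(D\otimes_AA_\infty)$-algebras, and $C/pC$ is $I_g$-almost finite projective over $A_\infty/pA_\infty.$ That is, for each $\epsilon\in I_g,$ multiplication by $\epsilon$ on $C/pC$ factors through a finite free $A_\infty/pA_\infty$-module.

\begin{lemma}[{cf. \cite{clmst}}]\label{zero}
If $N$ is killed by $I_g$ and by a power of $(x)$ then $\lm_\infty(N)=0.$
\end{lemma}

\begin{proof}
It is enough to treat $N=A_\infty/(I_g,x).$ The tilt $A_\infty^\flat$ is the perfection of $k[[x_1,\ldots,x_r]],$ completed $x_1$-adically in mixed characteristic, and $A_\infty^\flat/(x)=A_\infty/(x).$ Since $A_\infty/I_g$ is a proper perfectoid quotient of $A_\infty,$ its tilt is a proper perfect quotient of $A_\infty^\flat.$ Choose $\gamma\neq0$ in the kernel. Then $N$ is a quotient of $A_\infty^\flat/(\gamma^{1/q},x)$ for every $q.$

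The expansion of $\gamma$ has only finitely many terms below any given degree. Let $x_1^{\alpha_1}\cdots x_r^{\alpha_r}$ be its least monomial in the degree lexicographic order. Passing to initial terms, we get $\lm_\infty(N)\leq1-\prod_i(1-\alpha_i/q)$ for large $q.$ This tends to zero.
\end{proof}

\begin{lemma}\label{algebra}
For every $D$ there is a $(D\otimes_AA_\infty)$-algebra $C=C_D$ such that
$$
0<\lm_\infty(C/xC)<\infty\quad\mbox{and}\quad\lm_\infty(H_i(K(x)\otimes C))=0\ \mbox{ for } i>0.
$$
\end{lemma}

\begin{proof}
Put $C=(D\otimes_AA_\infty)_{\perfd}.$ In characteristic $p$ this is unchanged if $D$ is replaced by $A[D^q],$ which is generically separable over $A$ for large $q.$ So the Almost Purity Theorem applies with some $g\neq0.$

In characteristic $p,$ the factorization through free modules shows that $I_g$ kills the higher Koszul homology of $x$ on $C.$ In mixed characteristic it shows the same for $x_2,\ldots,x_r$ on $C/pC.$ Moreover, the $p$-torsion of the perfectoid ring $C$ is killed by every $p^{1/q},$ so the Koszul homology of $x_2,\ldots,x_r$ on this torsion has normalized length zero. In either case the vanishing follows from Lemma \ref{zero}.

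Put $\theta_q=(x_1\cdots x_r)^{1-1/q},$ a generator of the socle of $A_q/(x).$ By Lemma \ref{zero}, some $\epsilon\in I_g$ is nonzero modulo $(x).$ So $\theta_q\in(\epsilon,x)$ for some $q.$ The image of the map
$$
\theta_q:C/x^{1/q}C\longrightarrow C/xC
$$
lies in $\epsilon(C/xC),$ hence in a finitely generated $A_\infty$-module. Its kernel is killed by $I_g,$ because the same map for a free $A_\infty/pA_\infty$-module is injective. Therefore
$$
\lm_\infty(C/xC)\leq q^r\lm_\infty(C/x^{1/q}C)<\infty.
$$

Finally, $B$ is perfectoid, so it is a $C$-algebra. Since $x^{1/q}$ is regular on $B,$ we have $\theta_q\notin xB$ for every $q.$ Hence $A_\infty/(x)$ embeds in $C/xC,$ and $\lm_\infty(C/xC)\geq1.$
\end{proof}

Let $\Pc$ be the thick subcategory of the derived category of $A^+$ formed by the perfect complexes which become exact on inverting any one of the $x_i.$

\begin{proposition}\label{euler}
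There exist a real function $\chi$ on $\Pc,$ and a nonnegative real function $\Lambda$ on finitely presented $A^+$-modules killed by a power of $(x),$ with the following properties:

{\rm (1)} $\Lambda(N\otimes_AA^+)=\lm(N)$ for every $A$-module $N$ of finite length.

{\rm (2)} $\Lambda$ is additive on direct sums. If $N_1\to N_2\to N_3\to0$ is exact then $\Lambda(N_3)\leq\Lambda(N_2)\leq\Lambda(N_1)+\Lambda(N_3).$

{\rm (3)} $\chi$ is additive on exact triangles.

{\rm (4)} If $G\in\Pc$ has homology only in degree zero then $\chi(G)=\Lambda(H_0(G))\geq0.$
\end{proposition}

\begin{proof}
Put $\lm_D(-)=\lm_\infty(-)/\lm_\infty(C_D/xC_D).$ By Lemma \ref{algebra} and induction on the length, every $A$-module $N$ of finite length satisfies
$$
\lm_D(N\otimes_AC_D)=\lm(N),\qquad\lm_D(\Tor_i^A(N,C_D))=0\ \mbox{ for }i>0.\eqno{(A)}
$$
Fix an ultrafilter on the directed set of the rings $D$ which contains every final segment. All limits in this proof are taken along it.

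A module $N$ as in the statement descends to a module $N_0$ of finite length over some $D_0.$ Put
$$
\Lambda(N)=\lim_D\lm_D(N_0\otimes_{D_0}C_D).
$$
By $(A),$ the terms are bounded by $\lm(N_0).$ Isomorphisms and right exact sequences also descend to some $D.$ So $\Lambda$ is well defined and satisfies (1) and (2).

An object $G$ of $\Pc$ is represented by a bounded complex of finite free modules on which $x_1^j,\ldots,x_r^j$ are null-homotopic for some $j.$ Descend it, with the homotopies, to a complex $G'$ over some $D_0.$ Then $G'\otimes K(x^j)$ has $G'[r]$ as a direct summand. Filtering $G'\otimes K(x^j)\otimes C_D$ by the terms of $G'$ and using $(A),$ we get
$$
\lm_D(H_i(G'\otimes C_D))\leq j^r\rank G'_{i+r}.\eqno{(B)}
$$
So we may put
$$
\chi(G)=\lim_D\sum_i(-1)^i\lm_D(H_i(G'\otimes C_D)).
$$
Since maps and homotopies descend, $\chi$ is well defined and satisfies (3).

For (4), take $G$ to be a nonzero minimal complex over the local ring $A^+.$ Then $G_i=0$ for $i<0.$ Let $G_s$ be its last nonzero term. The entries of the differential on $G_s$ generate a nilpotent ideal modulo $(x),$ so $H_s(G/xG)\neq0.$ On the other hand, $G/xG$ is quasi-isomorphic to $H_0(G)\otimes K(x).$ Hence $s\leq r.$ Now $(B)$ shows that only $H_0$ contributes to $\chi(G).$
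\end{proof}

The next lemma compares $\Lambda$ with ordinary length.

\begin{lemma}\label{compare}
Let $T$ be a finite local $A$-algebra of dimension $r$ such that $T[1/g]$ is \'etale over $A[1/g],$ where $0\neq g\in A.$ Let $\Sigma$ be the set of $A$-algebra maps $T\to A^+.$ For a $T$-module $N$ of finite length, put
$$
\Lambda_T(N)=\sum_{\sigma\in\Sigma}\Lambda(N\otimes_{T,\sigma}A^+).
$$

{\rm (1)} There is a constant $\kappa$ such that $|\Lambda_T(N)-\lm(N)|\leq\kappa\,\lm(N/gN)$ for every $N.$

{\rm (2)} If $u$ is a system of parameters of $T$ then $\Lambda_T(T/(u))$ equals the multiplicity $e_0((u),T).$
\end{lemma}

\begin{proof}
(1) The ring $A^+[1/g]$ is a normal domain with algebraically closed fraction field, so its finite \'etale algebras split. Hence
$$
\phi:T\otimes_AA^+\longrightarrow\prod_{\sigma\in\Sigma}A^+
$$
becomes an isomorphism on inverting $g.$ Both sides are finitely presented over $T\otimes_AA^+.$ So there is a linear map $\psi$ in the other direction with $\phi\psi=g^a$ and $\psi\phi=g^a$ for some $a.$

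Tensor these maps with $N$ over $T.$ We get maps in both directions between $U=N\otimes_AA^+$ and $U'=\bigoplus_\sigma N\otimes_{T,\sigma}A^+,$ with cokernels killed by $g^a.$ Each summand of $U'$ is a quotient of $U.$ So Proposition \ref{euler} gives $\Lambda(U)=\lm(N)$ and
$$
|\Lambda(U')-\Lambda(U)|\leq\max\{\Lambda(U/g^aU),\Lambda(U'/g^aU')\}\leq a|\Sigma|\,\lm(N/gN).
$$

(2) Each $\sigma(u)$ is a system of parameters of $\sigma(T).$ By parts (3) and (4) of Proposition \ref{euler}, applied to Koszul complexes, $\Lambda_T(T/(u^j))=j^r\Lambda_T(T/(u)).$ Further, $\lm(T/(g,u^j))=O(j^{r-1}),$ and $\lm(T/(u^j))/j^r$ tends to $e_0((u),T)$ by Lech's limit formula. Now use (1).
\end{proof}

\section{A Lower Bound for the Euler Characteristic}

In this section, $Q$ is a commutative ring, not necessarily Noetherian, and $w=w_1,\ldots,w_c$ is a regular sequence in $Q$ with $c\geq1.$ Let $\Tc$ be the thick subcategory of the derived category of $Q$ generated by $Q/(w).$ Let $\chi$ be a real function on $\Tc$ which is additive on exact triangles and is nonnegative on objects with homology only in degree zero.

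\begin{theorem}\label{bound}
Let $F:\ 0\to F_c\to\cdots\to F_0\to0$ be a complex of finite free $Q$-modules which becomes exact on inverting any one of the $w_i.$ Let $0=a_0<a_1<\cdots<a_c$ be integers such that the entries of $F_i\to F_{i-1}$ lie in $(w)^{a_i-a_{i-1}}$ for each $i.$ Then $F\in\Tc$ and
$$
\chi(F)\ \geq\ \frac{a_1a_2\cdots a_c}{c!}\,\rank(F_0)\,\chi(Q/(w)).
$$
\end{theorem}

\begin{proof}
Put $\beta_i=\rank F_i$ and $\varepsilon=\chi(Q/(w)).$ Since $F[1/w_1]$ is exact, $\sum(-1)^i\beta_i=0.$ For large $j$ each $w_i^j$ is null-homotopic on $F.$ So $F$ is a summand of $F\otimes K(w^j),$ and $F\in\Tc.$

\smallskip
{\it Step 1: A vector bundle.} Let $\PP=\PP^{c-1}_\Z.$ Multiplication of binary linear forms gives a finite flat map $\nu:(\PP^1_\Z)^{c-1}\to\PP$ of degree $(c-1)!,$ with $\nu^*\Oc(1)=\Oc(1,\ldots,1).$ For $1\leq m\leq c,$ put
$$
\Ec_m=\nu_*\Oc(\rho_1-1,\ldots,\rho_{c-1}-1),\qquad
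\rho_l=\begin{cases}a_l&\mbox{if }l<m,\\ a_{l+1}+1&\mbox{if }l\geq m.\end{cases}
$$
By the K\"unneth formula, the cohomology of $\Ec_m(-j)$ over any base ring vanishes if $j$ is one of the $\rho_l.$ Otherwise it is free and concentrated in degree $\#\{l:\rho_l<j\}.$ In both cases the alternating sum of its ranks is $\prod_l(\rho_l-j).$

Let $\Ec=\Ec_1\oplus\cdots\oplus\Ec_c,$ a bundle of rank $c!.$ Since $a_l\leq\rho_l\leq a_{l+1}+1,$ we have, for $0\leq i\leq c,$
$$
H^q(\Ec(-j))=0\quad\mbox{if } j\leq a_i \mbox{ and } q>i,\quad\mbox{or if } j>a_i\mbox{ and }q<i-1.\eqno{(C)}
$$
Put $P(j)=\prod_{l=1}^c(a_l-j).$ The alternating sum of the ranks of the $H^q(\Ec(-j))$ is the telescoping sum
$$
\sum_{m=1}^c\ \prod_{l<m}(a_l-j)\prod_{l>m}(a_l+1-j)=P(j-1)-P(j).\eqno{(D)}
$$

\smallskip
{\it Step 2: Two complexes on the blowup.} Let $Y\subseteq\PP^{c-1}_Q$ be the blowup of $(w),$ with exceptional divisor $E,$ so that $\Oc_Y(1)=\Oc_Y(-E).$ Since $w$ is a regular sequence, $E=\PP^{c-1}_{Q/(w)}$ and $R\Gamma(Y,\Oc_Y)=Q$ \cite[Expos\'e VII]{sga}. We denote the pullback of $\Ec$ to $Y$ again by $\Ec.$ By the assumption on the entries, the differentials of $F$ define a complex $\Gc$ with terms
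$$
\Gc_i=F_i\otimes\Ec(a_iE).
$$
It contains $\Gc'=F\otimes\Ec$ as a subcomplex.

\smallskip
{\it Step 3: The Euler characteristic of $\Gc.$} Each $R\Gamma(F\otimes\Oc_E(j))$ lies in $\Tc,$ and $\chi$ vanishes on it because $\sum(-1)^i\beta_i=0.$ Start from $R\Gamma(F\otimes\Oc_Y)=F$ and use the exact sequences
$$
0\to\Oc_Y(j+1)\to\Oc_Y(j)\to\Oc_E(j)\to0.
$$
They show that, for every integer $j,$ the complex $R\Gamma(F\otimes\Oc_Y(j))$ lies in $\Tc$ and has Euler characteristic $\chi(F).$ On $\PP,$ the bundle $\Ec$ has a finite resolution by finite sums of the $\Oc(j),$ and this stays exact on $Y.$ Hence $R\Gamma(\Gc')\in\Tc$ and $\chi(R\Gamma(\Gc'))=c!\,\chi(F).$

The sheaf $\Gc_i/\Gc'_i$ has a filtration with quotients $F_i\otimes\Ec(-j)|_E$ for $1\leq j\leq a_i.$ So $R\Gamma(\Gc)\in\Tc.$ Using $(D)$ and the fact that $P(a_i)=0$ for $i\geq1,$ we get
\begin{eqnarray*}
\chi(R\Gamma(\Gc))&=&c!\,\chi(F)+\varepsilon\sum_{i=1}^c(-1)^i\beta_i\,(P(0)-P(a_i))\\
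&=&c!\,\chi(F)-\varepsilon\beta_0\,a_1\cdots a_c.
\end{eqnarray*}
It is therefore enough to show that $R\Gamma(\Gc)$ has cohomology only in degree zero.

\smallskip
{\it Step 4: Vanishing.} On the affine chart of $Y$ where $w_i$ defines $E,$ the complex $\Gc$ consists of finite projective modules and becomes exact on inverting $w_i.$ So some power $w_i^s$ is null-homotopic on it, and we may take the same $s$ for all $i.$ Thus each inclusion $\Gc(jE)\to\Gc((j+s)E)$ is zero on homology sheaves. These sheaves occupy at most $c+1$ degrees, so a composite of $c+1$ such inclusions is zero on hypercohomology. With $t=(c+1)s,$ we get a surjection and an injection
$$
\mathbb H^{q-1}(\Gc(tE)/\Gc)\twoheadrightarrow\mathbb H^q(\Gc)\hookrightarrow\mathbb H^q(\Gc/\Gc(-tE)).
$$
The $i$-th term of $\Gc/\Gc(-tE)$ is filtered by sums of sheaves $\Ec(-j)|_E$ with $j\leq a_i.$ So by $(C)$ the group on the right vanishes for $q>0.$ The $i$-th term of $\Gc(tE)/\Gc$ is filtered by such sheaves with $j>a_i.$ So by $(C)$ the group on the left vanishes for $q<0.$ Hence $\mathbb H^q(\Gc)=0$ for $q\neq0.$
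\end{proof}

\section{The Multiplicity of a Flat Extension}

In this section, we prove the sharp multiplicity inequality. We begin with rings of the same dimension and of positive residue characteristic.

\begin{proposition}\label{charp}
Let $S/R$ be a flat extension with $\dim S=\dim R$ and with residue fields of characteristic $p>0.$ Put $c=\edim S-\edim R.$ Then $e_0(S)\geq(c+1)\,e_0(R).$
\end{proposition}

\begin{proof}
Put $d=\dim R.$ If $d=0$ then, in any characteristic,
$$
\lm(S)=\lm(S/\m S)\,\lm(R)\geq(1+\edim S/\m S)\,\lm(R)\geq(1+c)\,\lm(R).
$$
Let $d\geq1.$ We may assume that $R$ and $S$ are complete and that $S/\n$ is algebraically closed. By flatness and a prime filtration of $R,$
$$
e_0(R)=\sum_\p\lm(R_\p)\,e_0(R/\p),\qquad e_0(S)=\sum_\p\lm(R_\p)\,e_0(S/\p S),
$$
where $\p$ runs over the primes with $\dim R/\p=d.$ Going modulo $\p$ lowers $\edim S$ by no more than it lowers $\edim R.$ So we may assume that $R$ is a domain.

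Choose $T,$ $A$ and $g$ as in Lemma \ref{etale}, and put $r=\dim T.$ Choose $f$ and $T'$ as in Lemma \ref{nagata}, so that $\dim T'=d+c.$ If $c=0$ then $S=T/(f),$ and $e_0(S)\geq e_0(T)=e_0(R)$ because $f$ is a regular sequence. So let $c\geq1,$ and let $F$ be the minimal free resolution of $S$ over $T'.$ It has length $c,$ we have $F_0=T',$ and the entries of $F_1\to F_0$ lie in $\tf^2T'.$

Choose $y=y_1,\ldots,y_d$ in $T$ whose images generate a reduction of $\n.$ Since $J+(y)$ is $\tf$-primary, prime avoidance allows us to arrange, without changing this ideal, that $f,y$ is part of a system of parameters of $T.$ Choose $z=z_1,\ldots,z_c$ in $T$ whose images generate a reduction of the maximal ideal of $T/(f,y).$

Fix $j\geq1,$ and let $u$ be the sequence $f,y^j,$ of length $r-c.$ Fix an $A$-algebra map $\sigma:T\to A^+,$ and regard $A^+$ and $B$ as $T$-algebras through it. We claim that
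$$
\Lambda(A^+/(J,y^j)A^+)\ \geq\ (c+1)\,\Lambda(A^+/(u,z)A^+).\eqno{(E)}
$$

The ideals $(u)$ and $(f,y)$ have the same radical, so $z$ also generates a reduction of $\tf$ modulo $(u).$ Thus $\tf^s\subseteq(z)\tf^{s-1}+(u)$ for some $s\geq1.$ Let $M\geq r$ be an integer. Choose sequences $w$ and $v$ in $A^+$ with
$$
w_i^M=\sigma(z_i),\qquad v_i^{Ms}=\sigma(u_i).
$$
Then $v,w$ is a system of parameters of $D=\sigma(T)[v,w].$ Every discrete valuation $\omega$ which is nonnegative on $D$ satisfies
$$
\omega(\tf D)\geq\min\{\omega(zD),\ \omega(uD)/s\}=M\,\omega((v,w)D).
$$
Hence $\tf D\subseteq\overline{(v,w)^M}.$ By the Brian\c con-Skoda Theorem, $\tf B\subseteq(v,w)^bB,$ where $b=M-r+1.$

Put $Q=B/vB.$ This is a $T'$-algebra, $w$ is a regular sequence in it, and $\tf Q\subseteq(w)^b.$ The module $Q/(w)$ belongs to $\Pc,$ so restriction of scalars carries $\Tc$ into $\Pc.$ Therefore the function $\chi$ of Proposition \ref{euler} satisfies the assumptions of section 3. The complex $F\otimes_{T'}T/(u)$ is split exact on the punctured spectrum, so $F\otimes_{T'}Q$ becomes exact on inverting any $w_i.$ Theorem \ref{bound} now applies with $a_i=(i+1)b$ for $1\leq i\leq c,$ and it gives
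$$
\chi(F\otimes B/vB)\geq(c+1)\,b^c\,\chi(B/(v,w)B).
$$
Put $N=(Ms)^{r-c}.$ By the Cohen-Macaulay Theorem, $B/uB$ is filtered by $N$ copies of $B/vB,$ and $B/(u,z)B$ is filtered by $NM^c$ copies of $B/(v,w)B.$ Hence $F\otimes B/uB\in\Pc$ and
$$
\chi(F\otimes B/uB)\geq(c+1)\,(b/M)^c\,\chi(B/(u,z)B).
$$
The two Euler characteristics do not depend on $M,$ and $b/M\to1$ as $M\to\infty.$ The complex $F\otimes B/uB$ has length $c,$ its homology is killed by a power of $(z),$ and $z$ is a regular sequence of length $c$ on $B/uB.$ So by the acyclicity lemma its only homology is $H_0=A^+/(J,y^j)A^+.$ Thus $(E)$ follows from Proposition \ref{euler}(4).

Now sum $(E)$ over all $\sigma.$ By Lemma \ref{compare}(2),
$$
\Lambda_T(S/y^jS)\geq(c+1)\,e_0((f,y^j,z),T)=(c+1)\,j^d\,e_0((f,y,z),T)\geq(c+1)\,j^d\,e_0(R).
$$
Since $g$ is a nonzero divisor on $S,$ Lemma \ref{compare}(1) gives $\Lambda_T(S/y^jS)=\lm(S/y^jS)+O(j^{d-1}).$ Divide by $j^d$ and let $j\to\infty.$ The left side tends to $e_0((y),S)=e_0(S).$
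\end{proof}

To pass to residue characteristic zero we use the following form of Hochster's finiteness theorem \cite[Theorem 8.4.1]{bh}.

\medskip\noindent
{\bf Hochster's Theorem:} Suppose that a finite system of polynomial equations over $\Z$ has a solution in a regular local ring containing a field, in which the first $d$ unknowns form a regular system of parameters. Then it has such a solution in a regular local ring of positive characteristic.

\begin{proposition}\label{char0}
Proposition {\rm\ref{charp}} also holds in residue characteristic zero.
\end{proposition}

\begin{proof}
We may assume that $d=\dim R\geq1$ and that $R$ and $S$ are complete. A coefficient field $k_0$ of $R$ lies in a coefficient field $k$ of $S.$ Replacing $R$ by $R\,\widehat\otimes_{k_0}k$ and using the local criterion of flatness, we may assume that the residue fields agree and that $S$ is a finite free $R$-module.

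Let $x=x_1,\ldots,x_d$ generate a reduction of $\m.$ Then $R$ is finite over $A=k[[x]],$ of rank $e=e_0(R).$ Let $y=y_1,\ldots,y_d$ generate a reduction of $\n,$ and fix $j$ with
$$
\lm(S/y^jS)<j^d(e_0(S)+1).
$$

Describe $R$ by a presentation matrix $\Psi$ over $A,$ with $m$ rows, and a multiplication table. Describe $S$ by a multiplication table on a free $R$-module. Describe $\m,$ $\n$ and $y$ by finitely many coordinate vectors. Each of the following conditions is expressed by polynomial equations over $\Z$ in $x,$ these data and auxiliary unknowns:

(i) The tables make $R$ a commutative $A$-algebra and $S$ a commutative $R$-algebra.

(ii) The minors of $\Psi$ of size $m-e+1$ vanish.

(iii) For a fixed $N,$ we have $xR\subseteq\m,$ $\m^{N+1}=(x)\m^N,$ $\m S+yS\subseteq\n$ and $\n^N\subseteq xS.$

(iv) The $A$-modules $R/\m,$ $R/\m^2,$ $S/\n,$ $S/\n^2$ and $S/y^jS$ have their given lengths.

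\noindent For (iv), note that a finitely presented module has length $L$ if and only if it is isomorphic to $H_0$ of a complex filtered by $L$ copies of $K(x).$ Both the complex and the isomorphism are described by matrix equations.

By Hochster's Theorem, there is a solution over a regular local ring of positive characteristic. It gives a finite free extension $S'/R'$ of local rings of dimension $d,$ with $\edim R'=\edim R$ and $\edim S'=\edim S.$ By (ii) and (iii), $e_0(R')\geq e.$ By (iv),
$$
j^de_0(S')\leq\lm(S'/y^jS')<j^d(e_0(S)+1),
$$
so $e_0(S')\leq e_0(S).$ Now apply Proposition \ref{charp} to $S'/R'.$
\end{proof}

\begin{theorem}\label{mult}
Let $S/R$ be a flat extension whose closed fibre is Cohen-Macaulay. Then
$$
e_0(S)\ \geq\ (\codim S-\codim R+1)\,e_0(R).
$$
If $e_0(S)<3e_0(R)$ then the closed fibre is a complete intersection. If $e_0(S)<2e_0(R)$ then, in addition, $\codim S=\codim R.$
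\end{theorem}

\begin{proof}
We may assume that the rings are complete and that $S/\n$ is infinite. If the fibre has positive dimension, choose a superficial element $a\in\n\setminus\n^2$ which is regular on $S/\m S.$ Then $a$ is regular on $S,$ and $S/aS$ is flat over $R$ and has the same multiplicity and codimension as $S.$ So we may assume that $\dim S=\dim R.$ The inequality now follows from Propositions \ref{charp} and \ref{char0}. The other two assertions follow from it by Proposition \ref{ci} and Lemma \ref{nagata}.
\end{proof}

\begin{example}
The bound is attained for every $R$ and every value $c$ of $\codim S-\codim R.$ Indeed, for $S=R[Y_1,\ldots,Y_c]/(Y_1,\ldots,Y_c)^2$ we have $e_0(S)=(c+1)e_0(R).$ The assumption on the fibre cannot be dropped: if $R=k$ is a field and $S=k[[X,Y]]/(XY,Y^2)$ then $e_0(S)=1$ and $\codim S=1.$
\end{example}

\section{The Hilbert Function and the Chern Number of a Flat Extension}

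In this section, no assumption is made on the closed fibre. We use the following theorem \cite{be,si}.

\medskip\noindent
{\bf Theorem of Bennett and Singh:} If $\q$ is a prime ideal of a complete local ring $S$ and $\dim S/\q=\delta$ then $H^{(1)}_S(n)\geq H^{(\delta+1)}_{S_\q}(n)$ for every $n.$

\medskip
We also need the classical fact that hypersurfaces have the smallest Hilbert function for a given dimension and multiplicity.

\begin{lemma}\label{hyper}
Let $S$ be a Noetherian local ring of dimension $s,$ and let $1\leq e\leq e_0(S).$ Then, for every $n\geq0,$
$$
H^{(1)}_S(n)\ \geq\ \sum_{j=0}^{\min(n,\,e-1)}\binom{n-j+s}{s}.
$$
\end{lemma}

\begin{proof}
It is enough to prove the corresponding statement for a standard graded algebra $G$ over an infinite field. If $s=0,$ it says that $H^{(1)}_G(n)\geq\min(n+1,e),$ which is clear. If $s\geq1,$ let $G'$ be the quotient of $G$ by its largest ideal of finite length, and choose a linear form $a$ which is regular on $G'.$ Then $G'/aG'$ has dimension $s-1$ and the same multiplicity as $G,$ and $H^{(0)}_G\geq H^{(0)}_{G'}=H^{(1)}_{G'/aG'}.$ Apply induction and sum.
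\end{proof}

\begin{theorem}\label{main}
Let $S/R$ be a flat extension whose closed fibre has dimension $\delta.$

{\rm (1)} If $e_0(S)<3e_0(R)$ then Conjecture {\rm\ref{lh}} holds for $S/R.$

{\rm (2)} There is an integer $n_0,$ depending only on $\delta$ and the Hilbert function of $R,$ such that
$$
H^{(1)}_S(n)\geq H^{(\delta+1)}_R(n)\quad\mbox{for every }n\geq n_0.
$$

{\rm (3)} If $R$ is Cohen-Macaulay and $\dim S\geq1$ then one may take $n_0=2e_0(R)\dim S.$
\end{theorem}

\begin{proof}
We may assume that $R$ and $S$ are complete. Put $e=e_0(R)$ and $s=\dim S=\dim R+\delta.$

(1) Choose a prime $\q$ minimal over $\m S$ with $\dim S/\q=\delta.$ Then $S_\q/R$ is a flat extension with $\dim S_\q=\dim R.$ We have $H^{(1)}_S\geq H^{(\delta+1)}_{S_\q}$ by the Theorem of Bennett and Singh. Both sides are eventually polynomials of degree $s,$ so $e_0(S_\q)\leq e_0(S)<3e.$ By Theorem \ref{mult}, $\edim S_\q-\edim R\leq1.$ Hence $H^{(1)}_{S_\q}\geq H^{(1)}_R$ by Proposition \ref{ci}, applied to the completion of $S_\q.$ Summing $\delta$ times gives the assertion.

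(2) By (1), we may assume that $e_0(S)\geq3e.$ Then Lemma \ref{hyper} gives
$$
H^{(1)}_S(n)\geq\sum_{j=0}^{2e-1}\binom{n-j+s}{s}\quad\mbox{for }n\geq2e-1.\eqno{(F)}
$$
The right side depends only on $e$ and $s,$ and its leading term is $2e\,n^s/s!.$ The leading term of $H^{(\delta+1)}_R(n)$ is $e\,n^s/s!.$ This proves (2).

(3) Comparison with the powers of a minimal reduction of $\m,$ after extending the residue field, gives $H_R^{(\delta+1)}(n)\leq e\binom{n+s}{s}.$ For $0\leq j\leq n,$ we have
$$
\binom{n-j+s}{s}\Big/\binom{n+s}{s}=\prod_{i=1}^s\Big(1-\frac j{n+i}\Big)\geq1-\frac{js}{n+1}.
$$
So the right side of $(F)$ is at least $\big(2e-\frac{e(2e-1)s}{n+1}\big)\binom{n+s}{s}.$ For $n\geq2es,$ this is at least $e\binom{n+s}{s}.$
\end{proof}

\begin{corollary}\label{chern}
Let $S/R$ be a flat extension. If $i\leq\dim R$ is the least index with $e_i(S)\neq e_i(R)$ then
$$
(-1)^i\,(e_i(S)-e_i(R))>0.
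$$
In particular, if $\dim R\geq1$ and $e_0(S)=e_0(R)$ then $e_1(S)\leq e_1(R).$
\end{corollary}

\begin{proof}
The polynomials associated to $H^{(1)}_S$ and $H^{(\delta+1)}_R$ have the same degree, and the first $\dim R+1$ Hilbert coefficients of the second one are those of $R.$ Apply Theorem \ref{main}(2).
\end{proof}

\begin{corollary}
Let $R$ be a Noetherian local ring, not necessarily excellent, and let $\p$ be a prime ideal with $\dim R/\p=\delta.$ Then $H^{(1)}_R(n)\geq H^{(\delta+1)}_{R_\p}(n)$ for $n\gg0.$
\end{corollary}

\begin{proof}
Choose a prime $\q$ of $\widehat R$ minimal over $\p\widehat R$ with $\dim\widehat R/\q=\delta,$ and put $S=\widehat R_\q.$ By the Theorem of Bennett and Singh, $H^{(1)}_R\geq H^{(\delta+1)}_S.$ The extension $S/R_\p$ is flat, and $\dim S=\dim R_\p.$ By Theorem \ref{main}(1), either $H^{(1)}_S\geq H^{(1)}_{R_\p}$ in every degree or $e_0(S)\geq3e_0(R_\p).$ In both cases $H^{(\delta+1)}_S(n)\geq H^{(\delta+1)}_{R_\p}(n)$ for $n\gg0.$
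\end{proof}

\begin{example}
The inequality between the Chern numbers in Corollary \ref{chern} can be strict. Let $k$ be a field, and let
$$
R=k[[t^{12},t^{15},t^{33}]]\ \subseteq\ S=k[[t^4,t^{15},t^{33}]].
$$
Then $S$ is free over $R$ with basis $1,t^4,t^8.$ The values of $H^{(0)}_R$ are $1,3,3,4,4,\ldots,$ and those of $H^{(0)}_S$ are $1,3,4,4,4,\ldots.$ Thus $e_0(R)=e_0(S)=4,$ while $e_1(R)=5$ and $e_1(S)=4.$
\end{example}

\end{document}
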